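\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fs}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mass}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\la}{\lessapprox}
\newcommand{\ave}[1]{\langle#1\rangle}

\begin{document}

\title[Twin primes and Goldbach for the rational function field]
{The twin prime and Goldbach conjectures for the rational function field
in characteristic at least 5}
\author{Claude}
\date{Autonomous unpublished manuscript}

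\begin{abstract}
We prove the twin prime conjecture, and the binary Goldbach conjecture in large
degree, for polynomials over any fixed finite field of characteristic at
least 5. For every shift we obtain a lower bound of the conjectured order of
magnitude.
\end{abstract}
\maketitle

\section{Introduction}

Fix a finite field $\fq$ of characteristic $p$. A \emph{prime} is a monic
irreducible element of $\fq[x]$. We write $M_n$ for the monic polynomials of
degree $n$, and $|F|=q^{\deg F}$. For a non-zero $h\in\fq[x]$, put
\begin{equation}
\fs(h)=\prod_{P\mid h}\Big(1-\frac1{|P|}\Big)^{-1}
\prod_{P\nmid h}\Big(1-\frac1{(|P|-1)^2}\Big).
\end{equation}
For $q>2$, the twin prime conjecture asserts that $F$ and $F+h$ are infinitely
often both prime, and the Hardy--Littlewood heuristic predicts about
$\fs(h)q^n/n^2$ such $F$ in $M_n$. The Goldbach conjecture asks for a
representation of a given polynomial as a sum of two irreducibles of no larger
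degree.

These problems are well understood when $n$ is fixed and $q\to\infty$. See
Bender and Pollack \cite{BP} and Bary-Soroker \cite{BS} for odd $q$, and Carmon
\cite{Carmon} for even $q$. The last two papers rest on the independence of
discriminants which underlies Chowla's conjecture in the same limit
\cite{CR,Carmon}.

The true analogue of the problem over the integers keeps $q$ fixed and lets
$n\to\infty$. Here Car \cite{Car} proved an analogue of Chen's theorem. Hall
\cite{Hall} and Pollack \cite{Pollack} constructed infinitely many prime pairs
for constant $h$, and monomial $h$ was treated for $q>105$ in \cite{CHLPT}.
Sawin and Shusterman \cite{SS} obtained the twin prime and Goldbach asymptotics
for odd $p$ and $q>685090p^2$, and recently Gou, Wang and Xu \cite{GWX} did so
for all odd $q>10^{200}$. These two proofs need $q$ to outweigh the exponential
growth of certain Betti numbers, and they give nothing over a field such as
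$\mathbb F_5$.

In this paper we make no assumption on the size of $q$. Let $c\in\fq^\times$ and
$h\neq0$ be such that
\begin{equation}
\tau F=cF+h
\end{equation}
permutes $M_n$. That is, $\deg h\le n$, and the coefficient of $x^n$ in $h$ is
$1-c$.

\begin{thm}\label{main thm}
Let $q$ be any power of a prime $p\ge5$. There are constants $c_q>0$ and $n_q$
such that for all $n\ge n_q$ and every $\tau$ as above,
\begin{equation}
\#\{F\in M_n: F\text{ and }\tau F\text{ are prime}\}\ge c_q\,\fs(h)\frac{q^n}{n^2}.
\end{equation}
\end{thm}

\begin{cor}\label{main cor}
Let $p\ge5$ and $n\ge n_q$.
\begin{enumerate}
\item For every non-zero $h$ with $\deg h<n$, there is a prime $F\in M_n$ such
that $F+h$ is prime.
\item Every polynomial of degree $n$ is the sum of two irreducible polynomials
of degree $n$.
\end{enumerate}
\end{cor}

Part (1) is the case $c=1$. For part (2), if $G$ has leading coefficient $a$,
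choose $b\in\fq\setminus\{0,a\}$ and take $\tau F=(G-bF)/(a-b)$.

Brun's sieve shows that the bound in Theorem \ref{main thm} has the correct
order. We do not obtain the asymptotic formula, our constant $c_q$ is very
small, and the argument does not cover $p=2,3$.

The proof runs Chen's sieve \cite{Chen} on the polynomials with an odd number of
prime factors, among which ``at most two prime factors'' means ``prime''. This
requires cancellation in the M\"obius function against sieve weights of level
$\frac12$. As in \cite{CCG,SS}, we use the fact that $\mu(D+Es^p)$ is a shifted
quadratic character in $s$, whose modulus is a Wronskian. For small $q$ the
resulting sums are in general too short to estimate. They can be estimated,
however, when the modulus has only small prime factors, by the differencing
method of Heath-Brown \cite{HB1} and Graham and Ringrose \cite{GR}. Our main
point is that the lines with such a modulus cover almost every arithmetic
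progression evenly. It follows that the restrictions of $\mu$ to distinct
progressions of this kind satisfy a Bessel inequality. The dispersion method and
the factorization of linear sieve weights, due to Iwaniec \cite{Iwaniec}, then
take us to level $\frac12$. The only input from algebraic geometry is the
Riemann Hypothesis for curves.

\section{The M\"obius function along lines}\label{sec:lines}

\subsection{Conventions}
From now on $p\ge5$, $n\to\infty$, and all estimates are uniform in $\tau$. We
fix $\epsilon>0$ small in terms of $q$, and then $\eta>0$ small in terms of $q$
and $\epsilon$. The constants implied in $O(\epsilon)$, $O(J)$ and $O(\eta^in)$
depend only on $q$. All others may also depend on $\epsilon$ and $\eta$, as may
the constant $\delta>0$, which can change from line to line. A bound involving
$n^{-A}$ holds for every fixed $A$. We write $X\la Y$ for $|X|\le q^{o(n)}Y$,
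and $\LL$ for a factor $(\log n)^{O(1)}$. The symbol $\E$ and the norms
$\|\cdot\|_j$ refer to uniform averages. Euler's function is $\varphi$ and the
divisor function is $d_2$.

Let $V_a$ be the space of polynomials of degree $<a$, and let $V_a^p$ and $V_a'$
be the spaces of their $p$-th powers and their derivatives. A \emph{Hayes
character} \cite{Hayes} is a multiplicative character of monic polynomials which
depends only on a residue class and on some leading coefficients. If it is
non-trivial, with a modulus of degree $O(n)$ and $O(n)$ leading coefficients,
then the Riemann Hypothesis gives, for $a=O(n)$,
\begin{equation}\label{RH}
\sum_{P\in M_a\text{ prime}}\chi(P)\ll nq^{a/2},\qquad
\sum_{F\in M_a}\chi(F)\la q^{a/2}.
\end{equation}
See for instance \cite{Gorodetsky}.

\subsection{Heights and complexity}
For $\xi\in\fq((1/x))$, let $\Res\xi$ be the coefficient of $x^{-1}$ and let
$\psi(\xi)=\exp(2\pi i\operatorname{tr}_{\fq/\mathbb F_p}(\Res\xi)/p)$. Write
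$\xi\perp V$ if $\Res(\xi v)=0$ for all $v\in V$. The span $\Theta_a$ of
$x^{-1},\dots,x^{-a}$ is dual to $V_a$.

The \emph{height} $r_a(\xi)$ is the least $r\ge0$ such that $\xi l\perp V_{a-r}$
for some monic $l$ of degree at most $r$. It is at most $(a+1)/2$, and
$O(q^{2r})$ elements of $\Theta_a$ have height at most $r$. By Sylvester's
theorem on Hankel matrices \cite[\S1.3]{IK}, if $b+b'=a+1$ then
\begin{equation}\label{hankel}
\Res(\xi uv)\text{ has rank }\min(b,b',r_a(\xi))\text{ on }V_b\times V_{b'}.
\end{equation}

A function on $V_a$ or on $M_a$ has \emph{complexity} at most $J$ if it is
invariant under translation by $lV_{a-J}$, for some monic $l$ of degree at most
$J$. Up to doubling $J$, this means that it depends only on the residue modulo
$l$ and the top $J$ coefficients. The function $v\mapsto\psi(\xi v)$ has
complexity $r_a(\xi)$, and complexity is subadditive under products. We call a
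function \emph{simple} if it is a sum of $q^{o(n)}$ functions, each bounded by
$1$ and of complexity $o(n)$.

\subsection{Rough polynomials}
Put $z=n/\log^4n$. A polynomial is \emph{rough} if it has no prime factor of
degree $<z$, and $\rho$ is the indicator function of this property. A polynomial
of degree at most $n$ has at most $2^{n/z}$ monic rough divisors.

The fundamental lemma of the sieve\footnote{The sieve theorems that we quote
from \cite{FI} are stated there for rational primes. Their proofs use only an
ordering of the primes compatible with the norm, together with Mertens'
estimates, so they hold in $\fq[x]$. Compare \cite{Car}.}
\cite[Chapter 6]{FI} provides a majorant
$\nu(d)=\sum_{l\mid d}\nu_l\ge\rho(d)$, where $|\nu_l|\le1$, and $l$ is a
product of distinct primes of degree $<z$ with $\deg l\le n/\log^2n$. Its
relative error is $O(\exp(-\log^2n))$. Suppose that $B$ is rough and
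$\ell\ge\epsilon n$, and consider $\nu(D+Bu)$ as a function of $u\in V_\ell$.
This function is simple, and for fixed $j$,
\begin{equation}\label{nu}
\|\nu\|_j\ll n^{O(1)},\qquad \|\nu-\rho\|_j\ll n^{-A}.
\end{equation}
The first bound follows by expanding $\nu^j$. The second is the fundamental
lemma when $j=1$, and follows in general by interpolation.

\subsection{Pellet's formula on a line}
Let $0\le\beta\le n$ and $\epsilon n\le\ell\le n$. A \emph{block} is a
progression $D+BV_\ell$, where $B\in M_\beta$ is squarefree and
$D\in M_{\beta+\ell}$ is coprime to $B$. Put $t=\lceil3\eta n\rceil$ and choose
an integer $\gamma$ with
\begin{equation}\label{gamma}
0\le \ell-pt-(p-1)\gamma\le p^2 .
\end{equation}
We are still free to choose $\gamma$ modulo $p$. For a prime $e\in M_\gamma$, an
\emph{$e$-line} is a coset of $e^{p-1}V_t^p$ in $V_\ell$. Set
\begin{equation}
W_e(D)=B(eD)'-B'eD=B^2(eD/B)'.
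\end{equation}
Then $u\mapsto W_e(D+Bu)$ is constant on each $e$-line. We call a non-zero
polynomial \emph{friable} if all its prime factors have degree at most $\eta n$,
and the primes of degree at least $\eta n/2$ which divide it exactly once have
total degree greater than $\beta+\ell/2$.

\begin{lem}\label{line lem}
Let $D_i+B_iV_\ell$, $i=1,2$, be blocks with $D_1/B_1\ne D_2/B_2$; here we allow
$D_i$ to be non-monic. Let $\Lambda$ be an $e$-line on which both polynomials
$W_i=W_e(D_i+B_iu)$ are friable. If $\phi$ is a simple function on $V_\ell$,
then
\begin{equation*}
\E_{u\in\Lambda}\,\mu(D_1+B_1u)\mu(D_2+B_2u)\phi(u)\ll q^{-\delta n}.
\end{equation*}
\end{lem}
\begin{proof}
We may assume that $0\in\Lambda$, that $|\phi|\le1$, and that $\phi$ is
invariant under $lV_{\ell-J}$ with $\deg l\le J=o(n)$. Put
$F_i=D_i+B_ie^{p-1}s^p$ for $s\in V_t$. As $\gamma>\eta n$ we have $e\nmid W_i$.
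Hence $e\nmid B_iD_i$, and $W_i$ is coprime to $B_ie$. Pellet's formula gives
$\mu(F_i)=\pm\big(\frac{F_i'}{F_i}\big)$, and $B_ieF_i'\equiv W_i\pmod{F_i}$.
By quadratic reciprocity $\big(\frac{B_ie}{F_i}\big)$ does not depend on $s$,
and
\begin{equation*}
\mu(F_i)=\pm\Big(\frac{F_i}{W_i}\Big)
\end{equation*}
with a sign independent of $s$. Modulo a prime $P\mid W_i$ we have
$F_i\equiv B_ie^{p-1}(s+z_i)^p$ for some residue $z_i$.

The polynomial $\Delta=D_1B_2-D_2B_1$ is non-zero, of degree at most
$2\beta+\ell$. So there is a prime $P$ of degree at least $\eta n/2$ which
divides $W_1$ exactly once and has $P^2\nmid\Delta$. If $P\mid W_2$ as well,
then $z_1\not\equiv z_2$. For otherwise $e\Delta/B_1B_2$ and its derivative
$W_1/B_1^2-W_2/B_2^2$ would both vanish modulo $P$, giving $P^2\mid\Delta$.
Hence $P$ contributes to the summand a factor
$\Phi_0(s)=\pm\big(\frac{f(s)}P\big)$, where $f$ has a simple root and at most
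one other root.

Group the other prime factors of $W_1W_2$ into $O(1)$ moduli $Q$ of degree at
most $\eta n$, and add $Q=l$ to this list. The summand becomes
$\Phi_0\Phi_1\cdots\Phi_j$ with $j=O(1)$. For $i\ge1$, the function $\Phi_i$ is
bounded by $1$ and is invariant under a subgroup
$G_i=QV_{\lceil\eta n\rceil}\subset V_t$, which surjects onto $\fq[x]/P$.
Applying the Cauchy--Schwarz inequality once for each $G_i$, we get
\begin{equation*}
|\E_s\,\Phi_0\cdots\Phi_j|^{2^j}\le
\Big|\E_{s}\E_{g_i\in G_i}\prod_{\omega\in\{0,1\}^j}\Phi_0(s+\omega\cdot g)\Big|.
\end{equation*}
For all but a proportion $O(1/|P|)$ of the $g$, the polynomial
$\prod_\omega f(s+\omega\cdot g)$ has a simple root. By Weil's bound the right
side is $O(|P|^{-1/2})$.
\end{proof}

\section{Reduction to a bilinear sum}\label{sec:sieve}

We shall count prime pairs with a bounded weight, for which the two-point Chowla
conjecture can be proved. It is constructed in section \ref{sec:B1}.

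\begin{prop}\label{weight prop}
There is a function $\kappa:M_n\to[0,1]$ with mean $\kappa_0\gg1$ and with the
following properties. Write
$\kappa(F)=\sum_{\xi\in\Theta_n}\hat\kappa(\xi)\psi(\xi F)$, and let $\kappa_J$
be the part of this sum with $r_n(\xi)\le J$.
\begin{enumerate}
\item[(i)] $\sum_{F\in M_n}\kappa(F)\,\mu\rho(F)\,\mu\rho(\tau F)\ll q^nn^{-A}$.
\item[(ii)] $\|\kappa-\kappa_J\|_2\ll nq^{-\delta J}$ for $J\le\sqrt n$.
\item[(iii)] If $\xi\ne0$ occurs in $\kappa_{\sqrt n}$, and $R$ is squarefree of
degree at most $2n/3$, then $\psi(\xi F)$ has mean zero on each residue class
modulo $R$ in $M_n$.
\end{enumerate}
\end{prop}

Put $y=\frac14-\epsilon$. Let $m=P_1\cdots P_r$ be rough and squarefree, with
$\deg P_1\ge\dots\ge\deg P_r$. We call $m$ \emph{flexible} if
\begin{equation}\label{flex}
\deg(P_1\cdots P_{j-1}P_j^2)\le2yn\quad\text{for all }j.
\end{equation}
This includes $m=1$. For real coefficients $\lambda_m$, set
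\begin{equation*}
\sigma_\lambda(G)=\rho(G)\sum_{m\mid G}\lambda_m .
\end{equation*}
Our main estimate, proved in sections \ref{sec:bilinear} and \ref{sec:good}, is
the following.

\begin{prop}\label{bilinear prop}
Let $\lambda$ be bounded and supported on flexible polynomials. Let
$z\le\beta\le yn$, and let $b$ be a real function with $|b|\le\rho$. Then
\begin{equation}\label{bilinear}
\sum_{\substack{B\in M_\beta\\ B\text{ prime}}}\ \sum_{Y\in M_{n-\beta}}
b(Y)\,\kappa(BY)\,\mu\sigma_\lambda(\tau(BY))\ll q^nn^{-3-1/9}.
\end{equation}
\end{prop}

In the rest of this section we deduce Theorem \ref{main thm}. For functions on
$M_n$, define
\begin{equation*}
\mass(f)=n\,\E f,\qquad
\ave{f,g}=\frac{n^2}{\kappa_0\fs(h)}\,\E_{F}\,\kappa(F)f(F)g(\tau F).
\end{equation*}
Note that $\fs(h)\gg1$. The pair $(\tau^{-1},\kappa\circ\tau^{-1})$ also
satisfies Proposition \ref{weight prop}, and no other property of $\kappa$ will
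be used, here or in the proof of Proposition \ref{bilinear prop}. Therefore each
lemma below remains true when the two entries of $\ave{\cdot,\cdot}$ are
exchanged. There are only $O(q^{n-z})$ rough polynomials in $M_n$ which are not
squarefree, and we ignore them in this section.

\subsection{Sums without parity}
A \emph{type function} is a real function $f\ll\rho\,d_2^{O(1)}$ on $M_n$ which
depends only on the degrees of the prime factors. A \emph{sieve function} is a
function $\sigma_\lambda$, where $\lambda_m$ is bounded, depends only on the
degrees of the prime factors of $m$, and is supported on rough squarefree $m$ of
degree at most $(\frac12-\epsilon)n$. We call it flexible if all these $m$ are
flexible.

\begin{lem}\label{BV lem}
If $f$ is a type function and $\sigma$ is a sieve function, then
$\ave{f,\sigma}=\mass(f)\mass(\sigma)+O(n^{-A})$.
\end{lem}
\begin{proof}
We may assume $f\ge0$. Rough polynomials have at most $\log^4n$ prime factors,
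so \eqref{RH} and Newton's identities give $\sum f\chi\la q^{n/2}$ for the
characters in \eqref{RH}. For squarefree $M$ of degree at most
$(1-\epsilon)n/2$, write
\begin{equation*}
\sum_{F:\,M\mid\tau F}\kappa(F)f(F)
=\one_{(M,h)=1}\frac{\kappa_0}{\varphi(M)}\sum_Ff(F)+E_M .
\end{equation*}
We claim that $\sum_M|E_M|\ll q^nn^{-A}$. By (ii), Cauchy--Schwarz and the bound
$\|d_2\|_j\ll n^{O(1)}$, we may replace $\kappa$ by $\kappa_{\sqrt n}$. In the
same way we may ignore the $M$ which are not coprime to $h$, as they force $F$
to share with $h$ a prime of degree at least $z$.

Let $\xi$ be one of the $q^{O(\sqrt n)}$ remaining frequencies, with $l$ as in
the definition of its height. Expand $\one_{M\mid\tau F}\,\psi(\xi F)$ in Hayes
characters with modulus $Ml$ and $O(\sqrt n)$ leading coefficients. It is
supported on $q^{O(\sqrt n)}$ classes, so the non-trivial characters contribute
$\la q^{n/2}$. The coefficient of the trivial character vanishes for $\xi\neq0$,
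by (iii) applied to the radical of $Ml$. For $\xi=0$ it gives the main term, up
to $O(q^{n-z/2}/\varphi(M))$. This proves the claim.

For each $m$, we now apply the fundamental lemma to the non-negative sequence
$\kappa(F)f(F)\one_{m\mid\tau F}$, sifting $\tau F$ by the primes of degree
$<z$. The $m$ not coprime to $h$ are again negligible. With
$\Pi=\prod_{\deg P<z}(1-1/|P|)$, we have
\begin{gather*}
\prod_{\deg P<z,\ P\nmid h}\Big(1-\frac1{|P|-1}\Big)=\fs(h)\Pi\,(1+O(n^{-A})),\\
\mass(\sigma_\lambda)=n\Pi\sum_m\frac{\lambda_m}{|m|}+O(n^{-A}),
\end{gather*}
and the lemma follows.
\end{proof}

\subsection{Sums with parity}
The \emph{size} of a prime $P$ is $\deg P/n$.

\begin{lem}\label{II lem}
Let $f$ be a type function supported on polynomials with a prime factor of size
at most $y$, and let $\sigma$ be a flexible sieve function. If $f$ is bounded,
or if $\sigma=\rho$, then $\ave{f,\mu\sigma}=o(1)$.
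\end{lem}
\begin{proof}
Write $F=BY$ with $B$ a prime factor of least degree $\beta$, and share $f(F)$
equally among the choices of $B$. The resulting coefficient depends only on $Y$.
For bounded $f$, summing \eqref{bilinear} over $\beta$ gives $O(n^{-1/9})$. For
$\sigma=\rho$, this argument handles the part of $f$ where $|f|\le n^{1/10}$.
The remainder contributes at most $n^{-1/10}\ave{f^2,\rho}\ll n^{-1/10}\LL$, by
Lemma \ref{BV lem}.
\end{proof}

Let $\rho_a$ indicate that all prime factors have size greater than $a$. We use
the following subsets of $M_n$, which we identify with their indicator
functions.
\begin{itemize}
\item $\PP$ is the set of primes.
\item $\PP_2$ and $\TT_0$ consist of the products of two and of three primes
respectively, all of size $>\frac14$.
\item $\TT_1$ consists of the products of one prime with size in
$(\frac18,\frac14]$ and two primes of size $>\frac14$.
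\item $\mathcal E$ consists of the $F$ with $\rho_{1/8}(F)=1$ which have a prime
factor with size within $\epsilon$ of $\frac14$ or of $\frac12$.
\end{itemize}
By the prime polynomial theorem, $\mass(\mathcal E)=O(\epsilon)$.

\begin{lem}\label{parity lem}
Let $\sigma$ be a flexible sieve function, and suppose that
$|\sigma|\le\sigma^*$ for a sieve function $\sigma^*$ with $\mass(\sigma^*)$
bounded by an absolute constant. Then $\ave{f,\mu\sigma}=O(\epsilon)$ for
$f=\PP,\TT_0,\TT_1$ and large $n$.
\end{lem}
\begin{proof}
Put $g=\mu\sigma$. By Lemma \ref{BV lem}, $\ave{\mathcal E,|g|}=O(\epsilon)$.
Together with Lemma \ref{II lem}, this settles the case of $\TT_1$.

We have $\mass(g)\ll n^{-A}$. To see this, write the argument of $g$ as $md$,
replace $\rho(d)$ by $\nu(d)$, and use $\sum_{d\in M_a,\,l\mid d}\mu(d)\la1$.
Let $v(F)$ be the number of prime factors of $F$ with size in
$(\frac14,\frac12-\epsilon]$. Both $\rho$ and $v\rho$ are sieve functions, so
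Lemma \ref{BV lem} gives $\ave{\rho,g}=o(1)$ and $\ave{v\rho,g}=o(1)$. Also
\begin{equation*}
\ave{\mu\rho,g}=\lambda_1\ave{\mu\rho,\mu\rho}+\ave{\mu\rho,g-\lambda_1\mu\rho}=o(1),
\end{equation*}
by (i) and Lemma \ref{II lem}, since the prime factors of a flexible polynomial
have size at most $y$. By Lemma \ref{II lem} we may replace $\rho$ by $\rho_y$
in the first entry of all three estimates. Outside $\mathcal E$,
\begin{equation*}
\rho_y=\PP+\PP_2+\TT_0,\qquad v\rho_y=\PP_2+3\TT_0,\qquad
\mu\rho_y=-\PP+\PP_2-\TT_0 .
\end{equation*}
These relations can be solved for $\PP$ and $\TT_0$.
\end{proof}

\subsection{Chen's inequality with parity}
Consider products $m=P_1\cdots P_r$ of distinct primes with
$an\ge\deg P_1\ge\dots\ge\deg P_r\ge z$. Rosser's weights of level $b$ are
$\lambda^\pm_m=\mu(m)$ if $\deg(P_1\cdots P_{j-1}P_j^3)<bn$ for all odd $j$ (for
the sign $+$) or for all even $j$ (for the sign $-$), and $\lambda_m^\pm=0$
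otherwise. Let $\sigma^\pm_{a,b}$ be the corresponding functions. The linear
sieve \cite[Chapters 11 and 12]{FI} and Mertens' formula give
$\sigma^-_{a,b}\le\rho_a\le\sigma^+_{a,b}$ and
\begin{equation}\label{linear}
\begin{aligned}
\mass(\sigma^+_{a,b})&\le\tfrac2b+o(1)&&(1\le b/a\le3),\\
\mass(\sigma^-_{a,b})&\ge\tfrac2b\log\big(\tfrac ba-1\big)-o(1)&&(2\le b/a\le4).
\end{aligned}
\end{equation}
Writing $u$ for the size of $P$, put
\begin{equation*}
\sigma_1(G)=\sum_{P\mid G,\ \frac18<u\le y}\sigma^+_{1/8,\,2y-u}(G),\qquad
\sigma=\sigma^-_{1/8,\,2y}-\tfrac12\sigma_1,\qquad \sigma_2=\sigma^+_{y,\,2y}.
\end{equation*}
Rosser's condition at $j$ implies \eqref{flex} at $j$ and at $j+1$, and all the
primes involved have size at most $y$. So these are flexible sieve functions.
Both $\sigma_2$ and $\sigma$ satisfy the hypothesis of Lemma \ref{parity lem},
since $\sigma_2\ge0$ and
$|\sigma|\le2\sigma^+_{1/8,3/8}-\sigma^-_{1/8,2y}+\frac12\sigma_1$. By
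\eqref{linear}, $\mass(\sigma_2)\le4+O(\epsilon)$ and
\begin{equation*}
\mass(\sigma)\ge4\log3-\int_{1/8}^{1/4}\frac{du}{u(\frac12-u)}-O(\epsilon)
=2\log3-O(\epsilon).
\end{equation*}

Outside $\mathcal E$ we have $\sigma\le\rho_{1/8}(1-v_1/2)$, where $v_1$ counts
the prime factors with size in $(\frac18,\frac14]$. If this is positive, then
$v_1\le1$ and there are at most four prime factors. Hence
\begin{equation*}
\tfrac12(1-\mu)\sigma\le\PP+\TT_0+\tfrac12\TT_1+\mathcal E,\qquad
\PP\le\tfrac12(1-\mu)\sigma_2 .
\end{equation*}
By Lemmas \ref{BV lem} and \ref{parity lem}, the second inequality gives
$\ave{\PP,\TT_i}\le2\mass(\TT_i)+O(\epsilon)$ and
$\ave{\PP,\mathcal E}=O(\epsilon)$. The first then gives
\begin{equation}\label{final}
\ave{\PP,\PP}\ge\log3-2\mass(\TT_0)-\mass(\TT_1)-O(\epsilon).
\end{equation}
In section \ref{sec:computation} we check that the right side exceeds
$\frac1{30}$ for small $\epsilon$. Since $\kappa\le1$ and $\kappa_0\gg1$, this
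proves Theorem \ref{main thm}.

\section{Bounding the bilinear sum}\label{sec:bilinear}

\subsection{Good blocks}
We return to the notation of section \ref{sec:lines}. Choose $\gamma$ so that
$L=\ell+\gamma$ is prime to $p$. Then $W_e(D)$ has leading coefficient $L$ and
degree
\begin{equation*}
N=2\beta+L-1 .
\end{equation*}
Choose integers $d_0<\dots<d_r$ in $[\eta n/2,\eta n]$ with sum $N$, such that
some subfamily has sum within $\eta^3n$ of $N/2$. For example, take
$r+1=2\lceil 2N/(3\eta n)\rceil$ and all $d_i$ within $\eta^5n$ of $N/(r+1)$;
this gives $\gg n^r$ choices. Let $q^{-N}S$ be the probability distribution of
$QP_1\cdots P_r$, where $Q\in M_{d_0}$ and the primes $P_i\in M_{d_i}$ are
uniform and independent. Thus $S$ has mean $1$ on $M_N$, it is $O(n^r)$, and it
is supported on friable polynomials. We extend $S$ to be invariant under
$\fq^\times$.

For a constant $\delta_0>0$, call the block $D+BV_\ell$ \emph{good} if
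\begin{equation}\label{good}
\E_{u\in V_\ell}\big|\E_e\,S(W_e(D+Bu))-1\big|^2\le q^{-\delta_0n}.
\end{equation}
Here and below, $e$ runs over the primes in $M_\gamma$. Condition \eqref{good}
says that the lines with friable $W_e$ cover the block evenly.

\begin{prop}\label{good prop}
There is $\delta_0=\delta_0(q,\epsilon,\eta)>0$ such that the following hold.
\begin{enumerate}
\item[(a)] For each squarefree $B\in M_\beta$, at most $q^{\beta-\delta_0n}$ of
the blocks with modulus $B$ are not good.
\item[(b)] Let $0\le k<\beta\le yn$ and $\ell=n-\beta-k$. There are at most
$q^{\beta+k-\delta_0n}$ pairs $(B,m)$, with $B\in M_\beta$ a prime not dividing
$h$ and $m\in M_k$, for which the block $D\equiv h/m\pmod B$ is not good.
\end{enumerate}
\end{prop}

We postpone the proof to section \ref{sec:good}.

\begin{lem}\label{bessel lem}
Let $D_i+B_iV_\ell$, $1\le i\le K$, be good blocks with the same $\beta$ and
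$\ell$, and suppose that no fraction $D_i/B_i$ occurs more than $n$ times. Let
$|f|\le1$, and let $\phi_i$ be simple functions with
$\|\phi_i\|_2\le q^{O(\sqrt n)}$. Then
\begin{equation*}
\sum_{i=1}^K\big|\E_{u\in V_\ell}f(u)\mu(D_i+B_iu)\phi_i(u)\big|
\ll q^{O(\sqrt n)}K^{1/2}+q^{-\delta n}K .
\end{equation*}
\end{lem}
\begin{proof}
Absorb phases into the $\phi_i$ to remove the absolute values, and put
$S_{i,e}(u)=S(W_e(D_i+B_iu))$. By \eqref{good} we may insert the factor
$\E_eS_{i,e}(u)$ in the $i$-th term. By Cauchy--Schwarz, the square of the
resulting sum is at most
\begin{equation*}
\E_e\E_u\Big|\sum_iS_{i,e}(u)\mu(D_i+B_iu)\phi_i(u)\Big|^2 .
\end{equation*}
The pairs of indices with equal fractions contribute $q^{O(\sqrt n)}K$. For any
other pair $(i,j)$, the factor $S_{i,e}S_{j,e}\ll n^{O(1)}$ is constant on each
$e$-line, and Lemma \ref{line lem} applies wherever it is non-zero. These pairs
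contribute $O(q^{-\delta n}K^2)$.
\end{proof}

We now prove Proposition \ref{bilinear prop}. Write $\tau(BY)=md$. At a cost of
$O(q^{n-z/2})$, we may disregard the condition $(m,d)=1$, and discard the terms
in which $Bm$ is not coprime to $h$. We are left with
\begin{equation}\label{opened}
\sum_{\tau(BY)=md}\lambda_m\mu(m)\,b(Y)\,\kappa(BY)\,\mu\rho(d),
\end{equation}
and in every term $(BY,m)=(B,d)=1$. Put $k=\deg m$ and $w=n^{3/4}$.

We shall use the upper bound sieve in the following form. If $j\le3$ pairwise
non-proportional linear forms in $u\in V_\ell$ have rough slopes and
coefficients of degree $O(n)$, then they are all rough for a proportion
$\ll\LL n^{-j}$ of the $u$. Likewise, a proportion $\ll\LL/n$ of any progression
with rough modulus and at least $q^z$ terms is rough. In particular the terms of
\eqref{opened} with $\beta-w<k<\beta$ contribute $O(q^n\LL wn^{-4})$, which is
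acceptable.

\subsection{The terms with $k\le\beta-w$}
Fix $k$ and let $\ell=n-\beta-k$. For given $(B,m)$, the variable $Y$ runs over
one class modulo $m$, and
\begin{equation*}
Y=Y_0+c^{-1}mu,\qquad d=D+Bu\qquad(u\in V_\ell),
\end{equation*}
with $mD\equiv h\pmod B$. We choose $Y_0$ to depend only on $m$ and on the
class.

Replace $\rho(d)$ by $\nu(d)$, and then $\kappa$ by $\kappa_{\sqrt n}$. Each
value of $BY$ arises at most $n2^{n/z}$ times, so by \eqref{nu}, (ii) and
Cauchy--Schwarz the total error is $O(q^nn^{-A})$. A character $\psi(\xi\cdot)$
with $r_n(\xi)\le J$, evaluated at $BY$, has complexity at most $J$ in $u$. Hence
$\phi(u)=\nu(d)\kappa_{\sqrt n}(BY)$ is simple, with
$\|\phi\|_2\le q^{O(\sqrt n)}$. By Proposition \ref{good prop}(b) we may discard
the pairs $(B,m)$ whose block is not good.

Group the remaining pairs according to $(m,Y_0)$. Within a group, the function
$f(u)=b(Y)$ is fixed and the fractions $D/B$ are distinct, so Lemma
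\ref{bessel lem} applies. There are at most $q^{2k}$ groups, and their sizes $K$
add up to at most $q^{\beta+k}$. Therefore
\begin{equation*}
\sum K^{1/2}\le(q^{2k}q^{\beta+k})^{1/2}\le q^{\beta+k-w/2},
\end{equation*}
and these terms contribute $O(q^nn^{-A})$ in all.

\subsection{The terms with $k\ge\beta$}
Put $\beta_0=\max(0,\beta-\epsilon n)$. For each $m$, fix a factorization
\begin{equation*}
m=m_0m_1,\qquad k_0=\deg m_0\le\beta_0,\qquad j=\deg m_1\le2yn-\beta_0 .
\end{equation*}
To find one, assign the primes $P_1,P_2,\dots$ to the two factors in turn. By
\eqref{flex}, when $P_i$ is reached the two factors together have room for
degree $2\deg P_i$, so one of them can take it. Note that
$j\ge\beta-k_0\ge z$.

Fix $k_0$, and confine $j$ to one of $O(1)$ intervals $I$ of length
$\delta_0n/2$. Let $A_j(Y,m_0)$ be the sum of
$\lambda_m\mu(m)\kappa(BY)\mu\rho(d)$ over $B$ and over $m_1\in M_j$. Set
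$\omega=1$ if $k_0=0$, and $\omega=1/n$ otherwise. By Cauchy--Schwarz, the
square of this part of \eqref{opened} is
\begin{equation}\label{cauchy}
\ll\frac{\LL\,\omega\,q^{n-\beta+k_0}}n\sum_{j,\tilde\jmath\in I}C(j,\tilde\jmath),
\qquad C(j,\tilde\jmath)=\sum_{Y,m_0}\rho(Y)A_jA_{\tilde\jmath}.
\end{equation}
Put $X=q^{n+\beta-k_0}$. We shall show that
\begin{equation}\label{C bound}
C(j,\tilde\jmath)\ll\begin{cases}
\LL\,\omega Xn^{-7}&\text{always},\\
Xn^{-A}&\text{if }|j-\tilde\jmath|\ge w.\end{cases}
\end{equation}
Then \eqref{cauchy} is $O(\LL\omega^2q^{2n}n^{-6-1/4})$. Since
$\sum_{k_0}\omega\ll1$, this will complete the proof of Proposition
\ref{bilinear prop}.

Expand $C(j,\tilde\jmath)$ as a sum over $Y$ and over tuples
$(m_0,B,\tilde B,m_1,\tilde m_1)$ with
\begin{equation*}
\tau(BY)=m_0m_1d,\qquad\tau(\tilde BY)=m_0\tilde m_1\tilde d .
\end{equation*}
Necessarily $B\equiv\tilde B\pmod{m_0}$. So there are at most
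$U=q^{2\beta+j+\tilde\jmath}$ tuples, and each value of $BY$, or of $\tilde BY$,
occurs in at most $2^{O(n/z)}q^{\beta-k_0}$ terms.

If $\tilde B=B$, or if $m_1$ is not coprime to $\tilde B(B-\tilde B)$, then $B$
and $m$ leave only $O(nq^{\beta-k_0-z})$ choices for $\tilde B$. We discard
these tuples, and the symmetric ones, at a cost of $O(Xq^{-z/2})$. For the
others, $m_0m_1\tilde m_1$ is squarefree and
\begin{equation*}
Y=Y_0+c^{-1}m_0m_1\tilde m_1u,\qquad d=D+B\tilde m_1u,\qquad
\tilde d=\tilde D+\tilde Bm_1u,
\end{equation*}
where $u\in V_\ell$ and
\begin{equation*}
\ell=n-\beta-(k_0+j)-\tilde\jmath\ge n-\beta-4yn+\beta_0\ge3\epsilon n .
\end{equation*}
Note that $Uq^\ell=X$. By the upper bound sieve, the number of tuples is in fact
$O(\LL\omega Un^{-4})$, and $Y,d,\tilde d$ are all rough for a proportion
$O(\LL n^{-3})$ of the $u$. This gives the first bound in \eqref{C bound}.

For the second bound, assume $\tilde\jmath\ge j+w$. We have
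\begin{equation}\label{residue}
mD\equiv h\pmod B,\qquad m\tilde BD\equiv h(\tilde B-B)\pmod{\tilde m_1},
\end{equation}
so $d$ runs over a block with modulus $B\tilde m_1$. We claim that this block is
good for all but $O(Uq^{-\delta n})$ tuples.

To prove the claim, count the pairs of tuples which have the same $B$, the same
$\tilde m_1$ and the same block. Mark the entries of the second tuple with a
star. By \eqref{residue}, $m^*\equiv m\pmod B$, and $\tilde m_1$ divides
\begin{equation*}
Z=m^*(\tilde B-B)\tilde B^*-m(\tilde B^*-B)\tilde B .
\end{equation*}
As $k=k_0+j\ge\beta$, the number of choices of
$(B,m,m^*,\tilde B,\tilde B^*)$ is at most
\begin{equation*}
q^{\beta+k+(k-\beta)+2(\beta-k_0)}=q^{2\beta+2j}\le U.
\end{equation*}
If $Z\ne0$, there are $\la1$ choices of $\tilde m_1$. If $Z=0$, then the prime
$\tilde B^*$ divides $m\tilde B$ and determines $m^*$, so the first tuple leaves
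at most $n$ choices for the second. Hence there are $\la U$ pairs. By
Cauchy--Schwarz and Proposition \ref{good prop}(a), the number of tuples whose
block is not good is
\begin{equation*}
\la\big(Uq^{2(\beta+\tilde\jmath)-\delta_0n}\big)^{1/2}
=Uq^{(\tilde\jmath-j-\delta_0n)/2}\le Uq^{-\delta_0n/4},
\end{equation*}
as claimed. We discard these tuples.

Next we make three replacements, in this order: $\rho(Y)\rho(d)$ by
$\nu(Y)\nu(d)$, then $\kappa(BY)$ by $\kappa_{n^{1/4}}(BY)$, and then
$\kappa(\tilde BY)$ by $\kappa_{\sqrt n}(\tilde BY)$. Each costs $O(Xn^{-A})$,
by \eqref{nu}, (ii) and the bound above on the number of terms with a given $BY$
or $\tilde BY$. In the last step we also use
$|\kappa_{n^{1/4}}|\le q^{O(n^{1/4})}$. The product of the four new factors is a
simple function of $u$, of norm $q^{O(\sqrt n)}$.

Group the tuples according to $\tilde B$, $m_1$ and the class of $\tilde d$
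modulo $\tilde Bm_1$, and use one base point $\tilde D$ for each group. Within a
group, $f(u)=\mu\rho(\tilde d)$ is fixed. The fraction $D/(B\tilde m_1)$ leaves
at most $n$ choices for $(B,\tilde m_1)$, and then $m_0$ is determined by
\begin{equation*}
m_0(\tilde Bm_1D-B\tilde m_1\tilde D)=h(\tilde B-B)\neq0 .
\end{equation*}
So Lemma \ref{bessel lem} applies. There are at most $q^{2(\beta+j)}\le Uq^{-w}$
groups, whence $\sum K^{1/2}\le Uq^{-w/2}$. This proves \eqref{C bound}.

\section{Abundance of good blocks}\label{sec:good}

In this section we prove Proposition \ref{good prop}.

\subsection{Frequencies of large height}

\begin{lem}\label{weyl lem}
Let $J\le\delta n$ and $r_\ell(\xi)>J$. Then $\xi\perp e^{p-1}V_t^p$ for a
proportion $O(nq^{-\delta J})$ of the primes $e\in M_\gamma$.
\end{lem}
\begin{proof}
Suppose that this holds for a proportion at least $q^{-j}$ of all
$e\in M_\gamma$, where $j\ge1$ is at most a small multiple of $t$. It suffices
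to show that $r_\ell(\xi)\ll j$. The proportion equals
$\E_{s\in V_t}\E_{e\in M_\gamma}\psi(\xi s^pe^{p-1})$. As $(p-1)!\ne0$ in $\fq$,
Weyl differencing $p-2$ times shows that
$r_\gamma(\xi s^pe_1\cdots e_{p-2})=0$ for a proportion $q^{-O(j)}$ of the
$s\in V_t$ and $e_i\in V_\gamma$.

We remove the variables one at a time. Suppose that $r_a(\zeta v)\le j$ for a
proportion at least $q^{-j}$ of the $v\in V_b$, where $10j\le\min(a,b)$. By the
pigeonhole principle, there is one monic $l$ of degree at most $j$ with
$\zeta lv\perp V_{a-j}$ for a proportion at least $q^{-2j-1}$ of the $v$. So the
form $\Res(\zeta lvu)$ has rank at most $2j+1$ on $V_b\times V_{a-j}$. By
\eqref{hankel}, $r_{a+b-j-1}(\zeta l)\le2j+1$, and hence
$r_{a+b-1}(\zeta)\le3j+1$.

Applying this to each $e_i$ in turn, we find that $r_a(\xi s^p)\ll j$ for a
proportion $q^{-O(j)}$ of the $s$, where $a=(p-1)\gamma-O(1)$. After fixing $l$
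again, the $s$ with $\xi ls^p\perp V_{a-O(j)}$ form a subspace of codimension
$O(j)$ in $V_t$. The sums $v=\sum_{i<p}x^is_i^p$, with all $s_i$ in this
subspace, have codimension $O(j)$ in $V_{pt}$ and satisfy
$\xi lv\perp V_{a-O(j)}$. By \eqref{hankel} and \eqref{gamma} we get
$r_\ell(\xi)\ll j$.
\end{proof}

Suppose that for each $e$ we have a function $g_e$ on $V_\ell$ which is constant
on $e$-lines. Then $\hat g_e(\xi)=0$ unless $\xi\perp e^{p-1}V_t^p$, so
Cauchy--Schwarz and Parseval's identity give
\begin{equation}\label{tail}
\sum_{r_\ell(\xi)>J}|\E_e\,\hat g_e(\xi)|^2\ll nq^{-\delta J}\max_e\|g_e\|_2^2 .
\end{equation}

\subsection{Frequencies of small height}
The function $W/B^2$ has no residue at the roots of $B$ exactly when
$W'B'\equiv WB''\pmod B$; we then call $W$ \emph{residue-free}. The map
$f\mapsto f'/f$ is a homomorphism from $(\fq[x]/B^2)^\times$ onto $\fq[x]/B$,
and its kernel $\HH$ maps isomorphically onto $(\fq[x]/B)^\times$. The
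residue-free units form a coset of $\HH$. Let $[a]$ be the element of this coset
which lies above the unit $a$ modulo $B$, and put
\begin{equation*}
\mathcal X(a)=\{W\in M_N:\ W\equiv[a]\ (\mathrm{mod}\ B^2),\ \ W/B^2\text{ is a derivative}\}.
\end{equation*}
This is a coset of $B^2V_L'$. Given the congruence, the second condition says
that the coefficient of $x^{pi-1}$ in $W/B^2$ vanishes for
$1\le i\le T=\lfloor L/p\rfloor$. Hence for any function $\Phi$,
\begin{equation}\label{expand}
\E_{W\in\mathcal X(a)}\Phi(W)=\sum_{\theta\in\Theta_T}
\E_{W\in M_N,\,W\equiv[a]}\ \Phi(W)\,\psi(\theta^pW/B^2).
\end{equation}

Let $1\le J\le\eta^3n$. Let $\phi$ on $M_N$ and $\phi_1$ on $M_\gamma$ be
bounded by $1$, with complexity $O(J)$. Define
\begin{equation*}
\Delta(a)=\E_{W\in\mathcal X(a)}(S(W)-1)\phi(W),\qquad
Z_B(a)=\E_e\,\phi_1(e)\Delta(ea),
\end{equation*}
with the convention that $\Delta$ vanishes on non-units.

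\begin{lem}\label{count lem}
\begin{enumerate}
\item[(a)] For squarefree $B$, the mean of $|Z_B(a)|$ over the units $a$ is
$O(q^{O(J)-\delta n})$.
\item[(b)] Let $k,\beta,\ell$ be as in Proposition \ref{good prop}(b), and
choose a unit $a_B$ modulo each prime $B\in M_\beta$. Then
$\E_B\E_{m\in M_k}|Z_B(a_B/m)|\ll q^{O(J)-\delta n}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{good prop}]
Fix a block, and let $g(u)=\E_eS(W_e(D+Bu))-1$ and $a=-L^{-1}B'D$. By
\eqref{tail}, the frequencies of height greater than $J$ contribute
$n^{O(1)}q^{-\delta J}$ to $\|g\|_2^2$.

Each of the $O(q^{2J})$ other characters is constant on the cosets of
$l^pV_{\ell-pJ}$, for some $l$ of degree at most $J$. By \eqref{gamma} we have
$V_{L-pJ}=eV_{\ell-pJ}\oplus V_\gamma^p$. Therefore, if $e\nmid B$ and $u$ runs
over such a coset, $L^{-1}W_e(D+Bu)$ is uniformly distributed on a coset of
$B^2l^pV_{L-pJ}'$. This coset has relative density $q^{-O(J)}$ in
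$\mathcal X(ea)$. It is cut out there by a congruence modulo $l^p(l,B)^2$ and by
$O(J)$ leading coefficients. These conditions depend on $e$ only through its
residue modulo $l^{p+3}$ and $O(J)$ leading coefficients.

It follows that the Fourier coefficient of $g$ at such a character is at most
$q^{O(J)}\sum|Z_B(a)|+O(n^2q^{-\gamma})$. Here the sum is over a family of
$q^{O(J)}$ pairs of indicator functions $(\phi,\phi_1)$ which does not depend on
the block. Take $J$ to be a small enough multiple of $n$, and apply Lemma
\ref{count lem} and Markov's inequality.
\end{proof}

To prove Lemma \ref{count lem} we insert \eqref{expand}. Call $\theta$
\emph{major} if $r_T(\theta)\le\eta^2n$, and \emph{minor} otherwise.

\subsection{Bounding the major terms}
Let $\tilde\phi$ be bounded by $1$, and let it depend only on the residue modulo
$l$ and on some leading coefficients, with $\deg l$ and the number of
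coefficients both $O(\eta^2n)$. For a Dirichlet character $\chi$ modulo $B^2$,
we claim that
\begin{equation}\label{S chi}
\E_{M_N}(S-1)\tilde\phi\chi\la q^{O(\eta^2n)}\cdot
\begin{cases}q^{-N/2}&\text{if }\operatorname{cond}\chi\nmid l,\\
q^{-\eta n/2}&\text{if }\operatorname{cond}\chi\mid l.\end{cases}
\end{equation}
In the first case, fix $(W,l)$, which divides the factor $Q$ when
$W=QP_1\cdots P_r$. Expand $\tilde\phi$ in Hayes characters of $W/(W,l)$. Their
products with $\chi$ are non-trivial, and we apply \eqref{RH} to each variable.
In the second case $\tilde\phi\chi$ is $\one_{(W,B)=1}$ times a function of the
same kind as $\tilde\phi$. Fix the $P_i$, which we may assume do not divide $B$,
and write $\one_{(Q,B)=1}=\sum_{g\mid(Q,B)}\mu(g)$. A term with
$\deg g\le d_0-O(\eta^2n)$ has the same mean over $Q$ as the corresponding term
has over all $W\in M_N$. The other terms have mean at most $1/|g|$. This proves
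\eqref{S chi}.

Summing over the $q^\beta$ characters which are trivial on $\HH$, and noting
that $N/2-\beta=(L-1)/2$, we see that $(S-1)\tilde\phi$ has mean
$O(q^{-\eta n/3})$ on the residue-free units in $M_N$. In case (b) we have
$L\ge n-2\beta\ge2\beta+4\epsilon n$. We may then sum over all characters modulo
$B^2$, and obtain the same bound on each single class $[a]$.

A major $\theta$ has the form $b/l+\zeta$, where $\deg l\le\eta^2n$ and
$\deg\zeta<\eta^2n-T$. The value $\psi(\zeta^pW/B^2)$ depends on $O(\eta^2n)$
leading coefficients of $W$. For residue-free $W$, the function $(b/l)^pW/B^2$
has finite residues only at the roots of $l$. So by the residue theorem,
$\psi((b/l)^pW/B^2)$ depends only on $W$ modulo $l^{p+2}$. Thus
$\phi(W)\psi(\theta^pW/B^2)$ agrees with a function $\tilde\phi$ on
residue-free $W$. As there are $O(q^{2\eta^2n})$ major $\theta$, they contribute
$O(q^{-\delta n})$ to $\E_a\Delta(a)$, and in case (b) to each $\Delta(a)$.

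For minor $\theta$ we may replace $S-1$ by $S$. Indeed, $\phi$ is invariant
under $B^2l^pV_{L-O(J)}$ for some $l$ of degree $O(J)$, and
$\theta^pl^p\perp V_{L-O(J)}$ would imply $r_T(\theta)=O(J)$.

In both remaining arguments we divide the factors $Q,P_1,\dots,P_r$ into two
groups. This writes $S=S_1*S_2$ and $W=fg$, with $f\in M_\alpha$ and
$g\in M_{N-\alpha}$. After splitting the $f$ into $q^{O(J)}$ classes, $\phi(fg)$
depends only on $g$.

\subsection{Bounding the minor terms in case (a)}
We first show that
\begin{equation}\label{mean}
\E_a\Delta(a)\ll q^{O(J)-\delta n}.
\end{equation}
The proof is valid for any $L\in[\epsilon n,2n]$ which is prime to $p$. Choose
$|\alpha-N/2|\le\eta^3n$. For a residue $b$ modulo $B$, let
\begin{equation*}
\NN_b=\{f\in\fq[x]:f'\equiv bf\ (\mathrm{mod}\ B)\},\qquad b^*=B''/B'-b .
\end{equation*}
This is a module of rank $p$ over $\fq[x^p]$, with index $|B|$ in $\fq[x]$. If
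$f$ and $g$ are coprime to $B$, then $fg$ is residue-free exactly when
$f\in\NN_b$ and $g\in\NN_{b^*}$ for a (unique) $b$.

Write $fg/B^2=\sum_{i<p}x^ic_i$ with $c_i\in\fq(x^p)$, and set
$\{f,g\}=c_{p-1}$. On $\NN_b\times\NN_{b^*}$ this pairing takes values in
$\fq[x^p]$, because the fractional part of $fg/B^2$ is a derivative. It is a
perfect pairing: this is clear for $B=1$, and in general the two indices $|B|$
cancel the effect of $B^{-2}$ on the determinant.

Choose a basis $u_i$ of $\NN_b$ whose degrees are distinct modulo $p$, and let
$v_i$ be the dual basis of $\NN_{b^*}$. For each $j$ there is an $i$ with
$\deg(u_iv_j/B^2)\equiv p-1\pmod p$. The leading term then shows that
$\{u_i,v_j\}\neq0$. Hence $i=j$ and
\begin{equation}\label{dual}
\deg u_j+\deg v_j=2\beta+p-1 .
\end{equation}

Let $s(b)$ be the least integer $s\ge0$ such that neither $\NN_b$ nor
$\NN_{b^*}$ has a non-zero element of degree less than $\beta-s$. If
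$f\in\NN_b$, then $(f,B)^2\mid f$, and $f$ determines $b$ modulo $B/(f,B)$. So
\begin{equation}\label{skew}
\#\{b:s(b)\ge s\}\la q^{\beta-s}.
\end{equation}

Suppose first that $s=s(b)\le L/2-2\eta^3n$. By \eqref{dual}, all the $u_i$ and
$v_i$ have degree less than $\beta+s+p$. So $\NN_b\cap M_\alpha$ and
$\NN_{b^*}\cap M_{N-\alpha}$ are affine spaces of dimensions $\alpha-\beta$ and
$N-\alpha-\beta$. Put $H=\lfloor(L/2-2\eta^3n-s)/p\rfloor$. The two spaces are
invariant under translation by $\sum F_i^pu_i$ and by $\sum G_i^pv_i$
respectively, for $F_i,G_i\in V_H$. On these vectors,
\begin{equation*}
\Res(\theta^pfg/B^2)=\sum_i(\Res\theta F_iG_i)^p .
\end{equation*}
Let $r=r_T(\theta)$. Deleting rows and columns in \eqref{hankel}, we see that
this form has rank at least $p(r-(T+1-2H))\ge pr-2s-O(\eta^3n)$. By
Cauchy--Schwarz, the sum of $S_1(f)S_2(g)\phi(fg)\psi(\theta^pfg/B^2)$ over the
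units in the two spaces is therefore
\begin{equation*}
\la q^{N-2\beta-pr/2+s+O(J)+O(\eta^3n)}.
\end{equation*}
Sum over $b$ using \eqref{skew}, sum over the minor $\theta$, and divide by the
number $q^{N-\beta+o(n)}$ of residue-free units in $M_N$. The result is
\begin{equation*}
\la q^{O(J)+O(\eta^3n)}\sum_{r>\eta^2n}q^{2r-pr/2}\ll q^{O(J)-\delta n},
\end{equation*}
since $p\ge5$.

There remain $\la q^{\beta-L/2+2\eta^3n}$ values of $b$, which we treat
trivially. Let $n_1(b)$ be the sum of $S_1(f)$ over the $f\in\NN_b$ coprime to
$B$. Its mean $\bar n_1$ is at most $q^{\alpha-\beta}$. Applying \eqref{RH} to
the characters trivial on $\HH$ gives $\sum_b|n_1(b)-\bar n_1|^2\la q^\alpha$.
Hence the sum of $n_1(b)^2$ over the remaining $b$ is
$\la q^{2\alpha-\beta-L/2+O(\eta^3n)}$, and similarly for $S_2$. By
Cauchy--Schwarz, these $b$ contribute $\la q^{T-L/2+O(\eta^3n)}$ after summing
over $\theta$. This proves \eqref{mean}.

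Now expand $\Delta\ll n^{O(1)}$ in Dirichlet characters $\chi$ modulo $B$.
Passing from $\Delta$ to $Z_B$ multiplies the coefficient of $\chi$ by
$\E_e\phi_1(e)\chi(e)$. By \eqref{RH} this is $\la q^{O(J)-\gamma/2}$, unless
the conductor of $\chi$ divides the modulus of $\phi_1$. For these $q^{O(J)}$
characters, the coefficient of $\Delta$ itself is bounded by \eqref{mean}, after
absorbing the primitive character into $\phi$. Parseval's identity now gives
part (a) of Lemma \ref{count lem}.

\subsection{Bounding the minor terms in case (b)}
By \eqref{gamma}, both $T$ and $\gamma$ are $\ell/(p-1)+O(\eta n)$. This time
choose $\alpha$ so that
\begin{equation*}
H=L-1-\alpha=2T+\epsilon n/2+O(\eta n).
\end{equation*}
Then $\alpha=(p-2)T-\epsilon n/2+O(\eta n)$. Since $p\ge5$,
$\ell/2\ge\beta+2\epsilon n$ and $3\ell/4\ge2\beta-k+n/16$, we have
\begin{equation}\label{ranges}
\min(\alpha,H)\ge2T+\epsilon n/4,\qquad\alpha\ge\beta+T+\epsilon n,\qquad
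\alpha\ge2\beta-k+\epsilon n .
\end{equation}
Let $\rk\theta$ be the rank of $\Res(\theta^puv)$ on $V_\alpha\times V_H$.
Sorting monomials by their exponents modulo $p$ splits this form into $p$ Hankel
forms for $\theta$. So $\rk\theta\ge\min(p\,r_T(\theta),\alpha,H)-O(1)$ by
\eqref{hankel}, and therefore
\begin{equation}\label{rank sum}
\sum_{\theta\in\Theta_T}q^{-\rk\theta/2}\ll1,\qquad
\sum_{\theta\text{ minor}}q^{-\rk\theta/2}\ll q^{-\delta n}.
\end{equation}

For suitable phases $\varepsilon_m$, the minor $\theta$ contribute to
$\E_m|Z_B(a_B/m)|$ at most the absolute value of
\begin{equation*}
\Sigma_B=\E_{f,g}\,S_1(f)S_2(g)\phi(fg)\,G(fg)
\sum_{\theta\text{ minor}}\psi(\theta^pfg/B^2),
\end{equation*}
where $G(W)=q^{2\beta}\,\E_{m,e}\,\varepsilon_m\phi_1(e)\one_{W\equiv[ea_B/m]}$.
Let $G^+$ be the same average without the factor $\varepsilon_m\phi_1(e)$.
Apply Cauchy--Schwarz in $g$, and average $g$ over each coset of $B^2V_H$. This
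gives
\begin{equation*}
|\Sigma_B|^2\la q^{O(J)}\,\E_{f,\tilde f\in M_\alpha}R(f,\tilde f)\;
\E_{g\bmod B^2}\,G^+(fg)G^+(\tilde fg),
\end{equation*}
where $R(f,\tilde f)$ counts the pairs of minor $\theta,\tilde\theta$ with
$\theta^pf-\tilde\theta^p\tilde f\perp V_H$.

The inner average equals $\sum_\chi c_\chi\chi(f)\bar\chi(\tilde f)$, over the
characters modulo $B^2$, with $0\le c_\chi\ll1$. If $\chi$ is non-trivial on
$\HH$, then \eqref{RH} for $e$ and for $m$ gives $c_\chi\la q^{-\gamma-k}$. The
kernel $R$ is positive semidefinite, as it equals
$\E_{v\in V_H}\Psi(fv)\overline{\Psi(\tilde fv)}$ with
$\Psi(u)=\sum_{\theta\text{ minor}}\psi(\theta^pu)$. So we may replace the
$c_\chi$ by their upper bounds, and we obtain
\begin{equation}\label{two terms}
q^{-O(J)}|\Sigma_B|^2\la q^{2\beta-\gamma-k}\,\E\,R\,\one_{B^2\mid f-\tilde f}
+q^\beta\,\E\,R\,\one_{B\mid f'\tilde f-f\tilde f'} .
\end{equation}

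For fixed $\theta$, the probability that $\theta^pf$ induces a given functional
on $V_H$ is at most $q^{-\rk\theta}$. Let
$R_0(f)=\#\{\theta\in\Theta_T:\theta^pf\perp V_H\}$. Then \eqref{rank sum} gives
\begin{equation}\label{R bounds}
\E R\ll q^{-\delta n},\qquad\E R_0^2\ll1,\qquad R(f,\tilde f)\le q^TR_0(f).
\end{equation}

Consider the second term of \eqref{two terms}, averaged over $B$. If
$f'\tilde f\neq f\tilde f'$, only $O(n)$ primes $B$ are possible, so these pairs
contribute $\la\E R$. Otherwise $\tilde f/f$ is a $p$-th power. For given $f$
there are at most $\sum_{s^p\mid f}|s|$ such $\tilde f$, and this sum has
bounded mean square. By \eqref{R bounds} and \eqref{ranges}, these pairs
contribute $O(q^{\beta+T-\alpha})=O(q^{-\epsilon n})$.

In the first term of \eqref{two terms}, the pairs with $f=\tilde f$ contribute
$O(q^{2\beta-\gamma-k+T-\alpha})$, which is $O(q^{-\epsilon n/2})$ by
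\eqref{ranges}. Now fix $u=\tilde f-f\ne0$ and put $\zeta=\theta-\tilde\theta$.
The condition defining $R$ becomes $\zeta^pf-\tilde\theta^pu\perp V_H$. For
given $\zeta$, the mean over $f$ of the number of solutions $\tilde\theta$ is at
most $q^{T-\rk\zeta}$. It is also at most $q^{T-\lfloor H/p\rfloor}$, since
$uV_H$ contains polynomials of $\lfloor H/p\rfloor$ distinct degrees congruent
to $-1$ modulo $p$, and these impose independent conditions on $\tilde\theta$.
Taking the geometric mean of the two bounds and using \eqref{rank sum}, we get
$\E_fR(f,f+u)\ll q^{T-H/(2p)}$. So the pairs with $f\ne\tilde f$ contribute
$O(q^{T-\gamma-H/(2p)})=O(q^{-\delta n})$. This proves part (b) of Lemma
\ref{count lem}, and with it Proposition \ref{good prop}.

\section{The case $B=1$}\label{sec:B1}

It remains to prove Proposition \ref{weight prop}. Only two blocks are involved,
so Lemma \ref{bessel lem} is of no use, and we must find lines on which both
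moduli are friable. Take $\beta=0$ and $\ell=n$, and now choose $\gamma$ so that
$p$ divides $L=n+\gamma$. Let $\kappa(F)$ be the proportion of the primes
$e\in M_\gamma$ for which $(eF)'$ and $(e\,\tau F)'$ are both friable.

\subsection{Verifying (i)--(iii)}
Write $F=x^n+u$. For each $e$, the condition defining $\kappa$ is constant on
$e$-lines. For (i), replace $\rho$ by $\nu$ using \eqref{nu}, and apply Lemma
\ref{line lem} with $D_1=x^n$ and $D_2=x^n+h/c$. Property (ii) is a case of
\eqref{tail}.

If (iii) fails, then $\xi\perp RV_{n-\deg R}$. We also have $\xi\perp lV_{n-r}$
with $\deg l\le r\le\sqrt n$. As $V_{n-r}$ surjects onto $\fq[x]/R$, the
functional $\xi$ on $V_n$ factors through $\fq[x]/(l,R)$. The polynomial $(l,R)$
is squarefree of degree at most $\sqrt n$, so every space $e^{p-1}V_t^p$
surjects onto this quotient. But $\xi$ annihilates one of these spaces, since
$\hat\kappa(\xi)\neq0$. Hence $\xi=0$.

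\subsection{Bounding the mean from below}
We first observe that there is a constant $c_0>0$ with the following property.
If $l$ and $j$ are fixed, $n$ is large, and $U$ is uniform on a coset of
$l^pV_{L-j}$ contained in $V_{L+j}$, then $U'$ is friable with probability at
least $c_0$.

Indeed, split the coset into cosets of $l^pV_{L-j-2}$. On at least half of
these, $U'$ has a constant leading term, of some degree $N=L+O(1)$ with
$p\nmid N+1$. Up to a scalar, $U'$ is then uniform on the derivatives in $M_N$
which satisfy a condition of bounded complexity. By \eqref{mean} with $B=1$, the
mean of $S(U')$ is $1+o(1)$, so $U'$ lies in the support of $S$ with probability
$\gg n^{-r}$. The $\gg n^r$ choices of $d_0,\dots,d_r$ give disjoint supports,
and the implied constants do not depend on $l$ or $j$.

We now follow Hildebrand's argument for consecutive smooth integers
\cite{Hildebrand}, which uses a construction of Heath-Brown \cite{HB2}. For
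every $K$ there are distinct monic polynomials $a_1,\dots,a_K$ of equal degree
such that
\begin{equation}\label{HB}
(a_j-a_i)\mid a_i,\qquad\deg(a_i-a_1)\le\deg(a_j-a_i)\qquad(i<j).
\end{equation}
Start with $a_1=1$. Given $K$ such polynomials, put $a=xa_1\cdots a_K$, and pass
to $a+a_1,\dots,a+a_K,a$.

Take $K=\lceil2/c_0\rceil$ and $l=\prod_{i<j}(a_j-a_i)$. Fix $e$, and put
$E=eh/c$, which has degree at most $L$. Let $U\in V_L$ be uniform subject to
$U\equiv a_1^pE\pmod{l^p}$, and set
\begin{equation*}
U_i=U+(a_i-a_1)^pE .
\end{equation*}
Each $U_i'$ is friable with probability at least $c_0$. By inclusion-exclusion
there are $i<j$ such that $U_i'$ and $U_j'$ are both friable with probability at
least $K^{-2}$. By \eqref{HB}, $U_*=U_i/(a_j-a_i)^p$ is a polynomial of degree
at most $L$, and $U_j/(a_j-a_i)^p=U_*+E$. Division by a polynomial of bounded
degree preserves friability. So $U_*'$ and $(U_*+E)'$ are both friable for
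$\gg q^L$ polynomials $U_*\in V_{L+1}$.

Finally, $V_L=eV_n\oplus V_\gamma^p$ and $p\mid L$. Hence $(eF)'$ is uniformly
distributed on $V_L'=V_{L+1}'$ as $F$ runs over $M_n$, and
$(e\,\tau F)'=c(eF+E)'$. This shows that $\kappa_0\gg1$, and completes the proof
of Proposition \ref{weight prop}.

\section{Computations}\label{sec:computation}

Here we estimate the right side of \eqref{final}. By the prime polynomial
theorem,
\begin{equation*}
\mass(\TT_0)=\iint_{\frac14<u<v<1-u-v}\frac{du\,dv}{uv(1-u-v)}+o(1).
\end{equation*}
The region has area $\frac1{192}$, and on it $uv(1-u-v)\ge\frac1{32}$. So
$\mass(\TT_0)\le\frac16+o(1)$. Similarly, up to $o(1)$,
\begin{equation*}
\mass(\TT_1)=\int_{1/8}^{1/4}\int_{1/4}^{(1-u)/2}\frac{dv\,du}{uv(1-u-v)}
=\int_{1/8}^{1/4}\frac{\log(3-4u)}{1-u}\,\frac{du}u .
\end{equation*}
The function $\log(3-4u)/(1-u)$ is decreasing on this interval, because
$4(1-u)/(3-4u)>1>\log(3-4u)$. So the integral is at most
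$\frac87\log\frac52\cdot\log2<0.726$. Therefore, for large $n$,
\begin{equation*}
\log3-2\mass(\TT_0)-\mass(\TT_1)>1.098-0.334-0.726>\tfrac1{30},
\end{equation*}
which is the bound required in section \ref{sec:sieve}.\qed

\end{document}
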